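\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ired}{I_{\mathrm{red}}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tor}{Tor}

\title{An equivariant Atiyah--Floer theorem for homology spheres}
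\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We deform the Lagrangian Floer complex of a Heegaard splitting in the extended moduli space by a variable which counts intersections with the divisor at infinity. For an integer homology sphere, we prove that the result computes rational equivariant instanton homology, with the variable acting as one quarter of the $u$-map. Together with the Casson invariant, it determines Fr\o yshov's $h$-invariant and Floer's original instanton homology over $\Q$ with its mod $2$ grading.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a closed, connected, oriented $3$-manifold with a Heegaard splitting of genus $g$, and let $w\in H^2(Y;\Z/2)$. Following Manolescu and Woodward \cite{MW}, these data determine a closed symplectic manifold $X_g$, a smooth divisor $R_g\subset X_g$, and two Lagrangians $L_0,L_1\subset X_g\setminus R_g$. The manifold $X_g$ is a symplectic cut of the extended moduli space of flat $\SU(2)$-connections on the Heegaard surface. We make the cut where the holonomy around the puncture has trace $-1$. The pair $(Y,w)$ is \emph{admissible} if $w$ is non-zero on some closed oriented surface. The main theorem compares the following two modules. Coefficients are rational throughout.

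\begin{definition}
Make $L_0$ and $L_1$ transverse, and let $CF(L_0,L_1)$ be the free $\Q[q]$-module on $L_0\cap L_1$. Its differential counts each rigid holomorphic strip $\varphi$ in $X_g$ with weight $\pm q^{\varphi\cdot R_g}$. We write $\cH(Y,w)$ for its homology.
\end{definition}

\begin{definition}\label{def:gauge}
Let $Y$ be an integer homology sphere, and let $(C,d)$ be Floer's instanton cochain complex, with cohomology $I(Y)$. Let $v:C\to C$, $\delta:C\to\Q$ and $\delta'\in C$ be as in \cite{Fr1}. Thus $v$ represents four times the point class, and $dv-vd+2\delta'\delta=0$. The \emph{equivariant instanton homology} $\widehat I(Y)$ is the homology of
\[
\widehat C(Y)=(C\oplus C\oplus\Q)[u],\qquad
\widehat d(x,y,r)=\bigl(dx,\ (v-u)x-dy-2r\delta',\ \delta x\bigr).
\]
(See \cite[Section 7.3]{Don} and \cite{Mil} for this circle of constructions.) For an admissible pair we omit the summand $\Q$. Then $\widehat I(Y,w)$ is Floer's relatively $\Z/8$-graded group $I(Y,w)$, with $u$ acting by $v$.
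\end{definition}

\begin{introthm}\label{thm:main}
The module $\cH(Y,w)$ is well defined, and its isomorphism class depends only on $(Y,w)$. Suppose that either
\begin{enumerate}
\item[(a)] $Y$ is an integer homology sphere, or
\item[(b)] $(Y,w)$ is admissible.
\end{enumerate}
Then, with $u=4q$, there is an isomorphism of $\Q[q]$-modules
\[
\cH(Y,w)\cong\widehat I(Y,w).
\]
In case {\rm(a)}, $\cH(Y)$ has rank one, and its torsion submodule $T(Y)$ is isomorphic to Fr\o yshov's reduced group $\Ired(Y)$ with its $u$-map.
\end{introthm}

For a homology sphere, we grade $\cH(Y)$ modulo $2$ so that its free part is even. Put $\lambda(Y)=\frac12\chi(I(Y))$. By \cite{Tau} this is the Casson invariant up to a universal sign, so it is an intersection number of $L_0$ and $L_1$ modulo conjugation.

\begin{introthm}\label{thm:h}
There is a sign $\nu$, depending only on orientation conventions, such that every integer homology sphere $Y$ satisfies the following.
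\begin{enumerate}
\item $\chi(\Ired(Y))=\nu\chi(T(Y))$.
\item Fr\o yshov's invariant is $h(Y)=\lambda(Y)-\frac\nu2\chi(T(Y))$.
\item $I(Y)\cong T(Y)\oplus\Q^{2|h(Y)|}$ as $\Z/2$-graded spaces. Here the parity of $T(Y)$ is reversed if $\nu=-1$, and the last summand is even if $h(Y)>0$ and odd if $h(Y)<0$.
\end{enumerate}
\end{introthm}

\begin{remark}
The isomorphisms are obtained by comparing Jordan forms. We do not prove that they are natural, and we do not compare the $\Z/8$-gradings. See Section \ref{sec:gen}.
\end{remark}

These theorems give a rational, equivariant form of the Atiyah--Floer conjecture \cite{Ati} in its original setting, the trivial bundle over a homology sphere. Earlier comparison theorems concern bundles with no reducible flat connections. Dostoglou and Salamon treated mapping tori \cite{DS}. Daemi, Fukaya and Lipyanskiy treated admissible pairs \cite{DFL}, including the actions of the $\mu$-classes of curves and surfaces, but not of the point class. Wuebben has since treated cobordism maps in the framed theory over $\Z/2$ \cite{Wue}.

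For the trivial bundle the character variety is singular. Manolescu and Woodward replaced it by the complement of the divisor, which corresponds to putting $q=0$. Cazassus proved connected sum and surgery formulas for that theory \cite{Caz1} and constructed a Borel-equivariant version \cite{Caz2}. Daemi and Fukaya formulated the conjecture in terms of equivariant Floer homology of the divisor complement \cite{DF1}, and developed Floer theory in general smooth divisor complements \cite{DF2}. In this paper we keep the strips which cross the divisor, as in Seidel's relative Fukaya category \cite{Sei2}, and we use no Borel construction. The intersection number supplies the equivariant parameter. A related principle, that group actions on Fukaya categories are governed by Seidel elements, is due to Teleman \cite{Tel}.

The proof needs no new analysis of instantons. We show that $\cH$ and $\widehat I$ obey the same connected sum formula and, using \cite{DFL}, have the same dimension on admissible pairs. Connected sums with enough admissible pairs then determine the modules.

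Two symplectic points carry most of the argument. The first is compactness. The manifold $X_g$ is not monotone, and its divisor may contain spheres of non-positive Chern number. For our choice of cut, any such bubbling forces enough tangency with the divisor to occur in codimension two, so classical transversality suffices. This extends an argument of \cite{MW}, and it parallels the codimension two strata of \cite{DF2}. The second is a Gysin formula, in the spirit of \cite{Per}, which expresses $\cH$ of an admissible pair through the cone of a characteristic class minus a polynomial $f(q)$. We show that $f$ is linear with slope $\pm2$, using the fibrations of \cite{Sei1}.

Section \ref{sec:floer} constructs the complexes and the maps between them. Section \ref{sec:sum} treats connected sums and surgeries, and Section \ref{sec:adm} treats admissible pairs. Theorems \ref{thm:main} and \ref{thm:h} are proved in Section \ref{sec:proof}. The last section states two conjectures.

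\begin{remark}
We use the standard Fredholm, gluing and orientation theory for quilts and for clean intersections \cite{McS,Fra,Sch,LL,WW1}. We check relative spin structures and orientation local systems where they matter. Signs which do not affect the argument are written $\pm$.
\end{remark}

\section{Floer Homology Relative to the Divisor}\label{sec:floer}

\subsection{The Moduli Spaces}

Let $G=\mathrm{SO}(3)$, let $\Phi_g:\SU(2)^{2g}\to\SU(2)$ be the product of commutators, and let $N_g=\{\Phi_g\ne-1\}$. Write the eigenvalues of $\Phi_g$ as $e^{\pm\pi i\rho/2}$ with $0\le\rho<2$. The manifold $N_g$ is symplectic, and conjugation is a Hamiltonian $G$-action whose moment map is a multiple of $\log\Phi_g$ \cite[Sections 3 and 4]{MW}. For $\xi\in S^2$, let $r_\xi:\R/\Z\to G$ be the group of rotations about $\xi$, with Hamiltonian $\mu_\xi$. We scale the symplectic form $\omega$ so that $\max_\xi\mu_\xi=\rho$.

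Where $\rho>0$, the group $G$ acts freely and $\rho$ generates a free circle action. Let $X_g$ be the symplectic cut of $\{\rho\le\frac43\}$, and let $R_g$ be its divisor. The manifold $X_g$ is simply connected. The divisor is the disjoint union of the sets
\[
F_\xi=\mu_\xi^{-1}(\tfrac43),\qquad \xi\in S^2.
\]
Each $F_\xi$ is the maximum set of $\mu_\xi$. It has real codimension four and weights $(-1,-1)$.

For a surface $\varphi$ in $X_g$, write $k(\varphi)=\varphi\cdot R_g$. Its \emph{weighted area} is
\[
\varepsilon(\varphi)=\omega(\varphi)+\tfrac23k(\varphi).
\]

\begin{lemma}\label{lem:classes}
For $\beta\in\pi_2(X_g)$ we have $c_1(\beta)=\varepsilon(\beta)$ and $c_1(\beta)\equiv2k(\beta)\bmod4$. In particular, $\omega(\beta)\in\frac43\Z$.
\end{lemma}

\begin{proof}
By \cite[Section 4]{MW}, the class $c_1$ is divisible by $4$ on $N_g$, and it is proportional to the class of the degenerate form obtained by cutting at $\rho=2$. By the Duistermaat--Heckman formula, the latter class is $\varepsilon$. Rotating a path from the trivial representation to $F_\xi$ by $r_\xi$ gives a sphere $\beta_1$ with $\omega=\frac43$ and $k=1$. The weights at its poles have sums $0$ and $-2$, so $c_1(\beta_1)=2=\varepsilon(\beta_1)$. This fixes the constant of proportionality. The congruence holds because $\beta-k(\beta)\beta_1$ comes from $H_2(N_g)$.
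\end{proof}

We also use the principal $G$-bundles
\[
P_m=\Phi_m^{-1}(-1)\longrightarrow M_m=P_m/G.
\]
The space $M_1$ is a point. For $m\ge2$, both $P_m$ and $M_m$ are simply connected, and $\pi_2(M_m)=\Z$. In our normalization $c_1(M_m)=[\omega]$, and the minimal Chern number is $2$ \cite{MW,WW2}. We give $M_m$ the empty divisor, so that again $c_1=\varepsilon$.

\subsection{Lagrangians and Correspondences}\label{ss:lag}

The representations which extend over a handlebody form a $G$-invariant Lagrangian in $\Phi_g^{-1}(1)$, equivariantly diffeomorphic to $\SU(2)^g$. The group $H^1(\Sigma_g;\pm1)$ acts on $X_g$ by changing the signs of holonomies. We call the images of these Lagrangians under sign changes \emph{handlebody Lagrangians}. For a Heegaard splitting of $Y$, the Mayer--Vietoris sequence identifies the pairs $(L_0,L_1)$, up to simultaneous sign changes, with the classes $w\in H^2(Y;\Z/2)$.

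The fusion formula for the symplectic form \cite{AMM} gives two kinds of fibred coisotropic submanifolds.

First, let $L'\subset N_{g'}$ be a handlebody Lagrangian, possibly moved by a $G$-invariant Hamiltonian isotopy. Then $N_g\times L'\subset N_{g+g'}$ is coisotropic, with reduction $N_g$. The projection is equivariant and preserves the moment map. It therefore passes to the cuts and gives
\[
X_{g+g'}\supset\Gamma(L')\xrightarrow{\ \pi\ }X_g.
\]
The same holds with the factors in the other order. The manifold $\Gamma(L')$ is simply connected, and it meets $R_{g+g'}$ transversely in $\pi^{-1}(R_g)$. Since $\pi$ commutes with the circle actions, it identifies the complex normal bundles of the two divisors.

The bundle $\Gamma(L')\to X_g$ is associated to a $G$-bundle with $w_2$ dual to $R_g$, and $TL'$ is equivariantly a sum of $g'$ adjoint representations. Hence $w_2(\Gamma(L'))=g'[R_g]$. We use the background class $g[R_g]\bmod2$ on $X_g$, which makes these correspondences relatively spin.

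Second, for $g=m+m'$ we have the $G\times G$-bundle
\[
X_g\supset\Lambda=P_m\times P_{m'}\xrightarrow{\ \pi\ }M=M_m\times M_{m'}.
\]
The manifold $\Lambda$ is spin and lies in $\Phi_g^{-1}(1)$.

\subsection{The Definition of Floer Homology}

We consider quilts whose patches map to manifolds $X_g$ or $M$, and whose seam conditions are the graphs of the maps $\pi$ above. The boundary conditions are closed spin Lagrangians disjoint from the divisors. They are simply connected in $M$, and their fundamental groups have exponent at most two in $X_g$. At every end the conditions intersect cleanly. An end is an \emph{input}, an \emph{output}, or \emph{free}. At inputs and outputs we use the Morse complex of the intersection and count cascades. At a free end the intersection is connected, and the limit is unconstrained. The numbers $\omega$, $k$ and $\varepsilon$ are summed over the patches.

Twice any disc or annulus with these conditions can be capped off to spheres. Its Maslov index is therefore $2\varepsilon$, and it is even. For a disc the index is in fact divisible by $4$. This is clear for simply connected conditions, and it follows from the congruence in Lemma \ref{lem:classes} for Lagrangians in $X_g\setminus R_g$. Finally, $\pi_1(\Lambda)$ is generated by an orbit of $r_\xi$. Rotating a path to the trivial representation shows that this orbit bounds a disc with $\omega=k=0$.

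Almost complex structures are tame and domain dependent, and compatible near the Lagrangians. They preserve $TR_g$ and induce the standard complex structure on its normal bundle. On quilts other than translation invariant strips we also allow small Hamiltonian terms, vanishing to infinite order along divisors, seams and boundaries.

\begin{prop}\label{prop:compact}
Every solution has $k\ge0$. For generic data, moduli spaces of dimension at most one are compact up to the usual breaking at inputs and outputs.
\end{prop}

\begin{proof}
\emph{Step 1 (Positivity).} Pull back the line bundle of the divisor and its canonical section to each patch. By Subsection \ref{ss:lag} these fit together along the seams. We obtain a continuous, piecewise smooth section $\zeta$ with $|\bar\partial\zeta|\le\mathrm{const}\,|\zeta|$ near its zeros. It is non-zero on the boundary. By the similarity principle its zeros are isolated and have positive order, also on the seams. Thus $k\ge0$. The index and the limits determine $\varepsilon$, so they bound both $\omega$ and $k$.

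\emph{Step 2 (Tangencies).} If $\zeta$ vanishes to order $n$ at $z$, then its derivatives of order less than $n$ along a line through $z$ vanish. If $z$ is on a seam, take the line to be the seam. These $2n$ real equations are transverse on the universal moduli space. Indeed, for $j<n$ the linearized equation has local solutions with leading term $(z'-z)^j\eta$. Here $\eta$ is any vector tangent to the target or, on a seam, to $\Gamma(L')$. In both cases $d\zeta(\eta)$ is arbitrary. Cut off such a solution in an annulus around $z$ which is mapped off the divisor. The resulting error can be approximated by variations of the perturbation data. (For strips, compare \cite[Lemma 2.3]{MW} and \cite[Proposition 6.9]{CM}.) Letting $z$ move, we see that a zero of order $n$ has codimension at least $2(n-1)$. These codimensions add over distinct zeros.

\emph{Step 3 (Bubbles).} In a Gromov limit, let $\beta$ be the total class of the bubbles at a point $z$. Then $\omega(\beta)>0$, and deleting them lowers the index by $2\varepsilon(\beta)\in4\Z$. Let $n\ge0$ be the order of $\zeta$ at $z$ on the principal component. Counting the zeros of the approximating solutions near $z$ gives $n+k(\beta)\ge0$.

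If $k(\beta)\ge0$, the index drops by at least four. This covers all bubbles attached to constant strips or at boundary points. If $k(\beta)<0$, then $z$ is an interior point or lies on a seam of type $\Gamma$. So $\beta$ is spherical and $\omega(\beta)\ge\frac43$. By Step 2, the dimension drops by at least
\[
2\varepsilon(\beta)+2(|k(\beta)|-1)=2\bigl(\omega(\beta)+\tfrac13|k(\beta)|-1\bigr).
\]
This is a positive even integer. Hence no bubbling occurs in dimension at most one.

\emph{Step 4 (Free ends).} Whatever breaks off at a free end has $\omega>0$ and, by counting zeros, $k\ge0$. Its index is positive and even, so it is excluded as well.
\end{proof}

Counting with weights $q^k$ now defines finitely generated $\Z/2$-graded complexes $CF(L_0,L_1)$ over $\Q[q]$, and quilts define chain maps. The same proof applies to continuation maps and their homotopies. Thus the homology $HF(L_0,L_1)$ is independent of the data, and it is invariant under Hamiltonian isotopies supported off the divisor. For Lagrangians in $M$, the symbol $HF$ denotes the usual group over $\Q$.

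\begin{lemma}\label{lem:twist}
Suppose $L_0$ is simply connected. Twisting $CF(L_0,L_1)$ by the local system on the path space with monodromy $(-1)^{\ind/4}$ does not change its homology. If $L_0,L_1\subset X_g$ are both simply connected, then the $\Z/2$-graded module $HF(L_0,L_1)$ is unchanged by $q\mapsto-q$.
\end{lemma}

\begin{proof}
The complex is relatively $\Z/4$-graded. In a suitable basis, the twist changes the sign of the differential in one of the four degrees. This changes neither kernels nor images. In the second situation $(-1)^{\ind/4}=(-1)^k$ by Lemma \ref{lem:classes}.
\end{proof}

\subsection{Transfer Maps}

The \emph{leading part} of a differential or a quilt map is its part with $\varepsilon=0$. The leading part of a differential is the Morse differential. If the constant quilts are regular and the Hamiltonian terms are small, the leading part of a map is computed by the constant quilts.

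\begin{lemma}\label{lem:lead}
A quilt map, or a composition of such maps, is a quasi-isomorphism if its leading part is.
\end{lemma}

\begin{proof}
Since $\ind=2\varepsilon$ on closed classes, there is a real function $\mathfrak a$ on generators such that
\[
\varepsilon(\varphi)=\tfrac12\ind(\varphi)+\mathfrak a(x)-\mathfrak a(y)
\]
for a configuration from $x$ to $y$. With several inputs we add their values. Unroll each $\Z/2$-graded complex to a periodic $\Z$-graded one, and give the copy of $x$ in degree $n$ the level $\frac n2+\mathfrak a(x)$. Every term lowers the level by $\varepsilon\ge0$. This is a filtration by $\Q[q]$-submodules which is finite in each degree. The associated graded map is the leading part.
\end{proof}

The next construction is a form of the Y-map of Lekili and Lipyanskiy \cite{LL}. Let $V'\supset E\xrightarrow{\pi}V$ be one of the coisotropics $\Gamma(L')$ or $\Lambda$. Let $L_i\subset V$ and $L_i'\subset V'$ be cleanly intersecting pairs. Assume that $L_i'$ meets $E$ cleanly in a connected manifold $Q_i$ which $\pi$ fibres over $L_i$. Assume also that $L_i'=\pi^{-1}(L_i)$ for at least one $i$.

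Divide $\R\times[0,1]$ by the seam $\{0\}\times[0,1]$. Map the left half to $(V,L_0,L_1)$ and the right half to $(V',L_0',L_1')$. The endpoints of the seam are free ends, with intersections $Q_0$ and $Q_1$.

\begin{lemma}\label{lem:transfer}
If the orientation local systems on $Q_0$ and $Q_1$ are trivial, this quilt defines a chain map
\[
\Theta:CF(L_0,L_1)\longrightarrow CF(L_0',L_1').
\]
Its leading part sends a homology class to its preimage under $L_0'\cap L_1'\to L_0\cap L_1$.
\end{lemma}

\begin{proof}
The constant quilts are the points of $L_0'\cap L_1'$, and we must show that they are regular. Pass to tangent spaces, and suppose $L_1'=\pi^{-1}(L_1)$. Let $\ell=\ker\pi\subset E$. Choose a complement of $L_0'\cap\ell$ in $L_0'\cap E$, and extend it to a complement of $\ell$ in $E$. This gives a symplectic splitting
\[
V'=V\oplus W,\quad E=V\oplus\ell,\quad L_0'=L_0\oplus\ell',\quad L_1'=L_1\oplus\ell.
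\]
For split complex structures the linearized problem is the sum of the constant strip problems for $(L_0,L_1)$ and $(\ell',\ell)$, so it is surjective. For any tame structure the kernel consists of constants, by the energy identity. The index is unchanged, so surjectivity persists.
\end{proof}

If $Q_1\to L_1$ is a double cover, we may also equip $L_1$ with the local system $\pi_*\Q$. We then evaluate on the sheet selected by the limit at the free end.

\section{Connected Sums and Surgeries}\label{sec:sum}

For the groups of \cite{MW}, the analogues of the results in this section are due to Cazassus \cite{Caz1}.

\subsection{The Connected Sum Formula}

\begin{prop}\label{prop:kunneth}
For handlebody Lagrangians $L_i\subset X_g$ and $L_i'\subset X_{g'}$, there is a quasi-isomorphism
\[
CF(L_0,L_1)\otimes_{\Q[q]}CF(L_0',L_1')\longrightarrow CF(L_0\times L_0',L_1\times L_1').
\]
\end{prop}

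\begin{proof}
Perturb $L_0$ and $L_1'$ to make both pairs transverse. The sets $L_0\times L_0'$, $L_1\times L_0'$ and $L_1\times L_1'$ remain Lagrangian in $X_{g+g'}$, because each has an unperturbed factor. Lemma \ref{lem:transfer}, applied to $\Gamma(L_0')$ and $\Gamma(L_1)$, gives maps
\begin{align*}
CF(L_0,L_1)&\longrightarrow CF(L_0\times L_0',L_1\times L_0'),\\
CF(L_0',L_1')&\longrightarrow CF(L_1\times L_0',L_1\times L_1').
\end{align*}
Their leading parts are $x\mapsto[x\times L_0']$ and $y\mapsto[L_1\times y]$. Compose them with the triangle product.

At $(x,y)$ the two outer Lagrangians are transverse, and the tangent space of the middle one is spanned by its intersections with them. The linearized problem at the constant triangle is therefore a sum of constant strip problems, and it is regular. So the leading part of the composition is $x\otimes y\mapsto\pm(x,y)$. Now apply Lemma \ref{lem:lead}.
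\end{proof}

The genus one splitting of $S^3$ has a single generator, so stabilization does not change the homology. Diffeomorphisms of the surface which fix a disc act symplectically on $(X_g,R_g)$. By the Reidemeister--Singer theorem, $\cH(Y,w)$ depends only on $(Y,w)$. This proves the first assertion of Theorem \ref{thm:main}. From now on we often omit $w$. Since $\Q[q]$ is a principal ideal domain,
\begin{equation}\label{eq:kunneth}
\cH(S^3)=\Q[q],\qquad \cH(Y\#Y')\cong\Tor^{\Q[q]}_*(\cH(Y),\cH(Y')).
\end{equation}

\subsection{The Surgery Triangle}

Use coordinates $(A,B)$ on $N_1$, and put $\ell_\infty=\{A=1\}$ and $\ell_0=\{B=-1\}$. These spheres meet transversely at the $G$-fixed point $(1,-1)$. In an equivariant Darboux chart, their Lagrangian surgery is $G$-invariant and lies in $\Phi_1^{-1}(1)$.

The quotient $\Phi_1^{-1}(1)/G$ is the pillowcase, and $\ell_\infty$, $\ell_0$ are the preimages of two adjacent edges. The surgery rounds the corner between them. Moving the resulting arc to the diagonal of a face gives a Lagrangian isotopy to
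\[
\ell_1=\{A=B^{\pm1}\},
\]
where the sign depends on the choice of surgery, which we fix. The isotopy is Hamiltonian because the spheres are simply connected.

\begin{prop}\label{prop:triangle}
Let $L\subset X_g$ and $L^*\subset X_{g+1}$ be handlebody Lagrangians. The three modules $HF(L\times\ell,L^*)$, for $\ell=\ell_\infty,\ell_0,\ell_1$, form an exact triangle. Its cyclic order is universal. For compatible orientations of the three spheres, the parities of its maps depend at most on $g$.
\end{prop}

\begin{proof}
We use the argument of Biran and Cornea \cite{BC}. The trace of the surgery and of the isotopy is a simply connected spin Lagrangian cobordism $W\subset(X_1\setminus R_1)\times\C$ with three ends. Bend all the ends to the same side. Choose a properly embedded line $c\subset\C$ which crosses each end once, and which a compactly supported Hamiltonian isotopy moves off the projection of $W$.

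Consider $L\times W$ and $L^*\times c$ in $X_{g+1}\times\C$, with divisor $R_{g+1}\times\C$. Take almost complex structures which are products outside a compact part of $\C$, and in particular near the three crossings. The open mapping theorem confines strips to a compact set. Proposition \ref{prop:compact} then applies, because the sphere classes are those of $X_{g+1}$. The Floer complex of this pair is acyclic, since the Lagrangians can be made disjoint. By the open mapping theorem it is triangular with respect to the three crossings. Its diagonal blocks are the three complexes in the statement.
\end{proof}

Any knot is the core of a solid torus summand of a Heegaard handlebody. Hence three Dehn fillings along slopes of pairwise distance one lie in an exact triangle, with classes $w$ which agree on the knot exterior. By changing the signs of $A$ and $B$ in $L^*$, we can prescribe the extensions of $w$ over two of the fillings.

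\section{Floer Homology of Admissible Pairs}\label{sec:adm}

\subsection{Statement}

Let $(Z,w)$ be admissible. Choose a connected oriented surface $\Sigma'\subset Z$ of genus $m'\ge1$ on which $w$ is non-zero. Cut along $\Sigma'$ and take a Heegaard splitting. This gives
\[
Z=Z_0\cup_{\Sigma\sqcup\Sigma'}Z_1,
\]
where each $Z_i$ is obtained from $\Sigma'\times[0,1]$ by attaching $1$-handles on one side. After stabilizing, the genus $m$ of $\Sigma$ satisfies $m\ge2$ and $m\equiv m'\bmod2$.

The flat connections on $Z_i$ form an embedded Lagrangian $K_i\subset M=M_m\times M_{m'}$. It is an $\SU(2)^{m-m'}$-bundle over $M_{m'}$, and it is simply connected and spin. By \cite[Theorem 2]{DFL}, $HF(K_0,K_1)$ is isomorphic to the invariant part of $I(Z,w)$ under an involution of degree four. Hence
\begin{equation}\label{eq:DFL}
\dim I(Z,w)=2\dim HF(K_0,K_1).
\end{equation}
The choice of coherent orientations does not matter here. The path space has fundamental group $\Z$, generated by a loop of index four, so Lemma \ref{lem:twist} applies.

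Let $e\in H^4(M;\Q)$ be the pull-back of the transgression of a generator of $H^3(G;\Z)$ in $P_{m'}\to M_{m'}$. Thus $e=\pm\frac12p_1(P_{m'})$. Write $e*$ for its quantum action on $HF(K_0,K_1)$.

\begin{theorem}\label{thm:gysin}
There is a constant $c\in\Q$ such that
\[
\cH(Z,w)\cong HF(K_0,K_1)\oplus HF(K_0,K_1),
\]
where $q$ acts on the two summands by $\pm\bigl(\frac12(e*)+c\bigr)$, with opposite signs. In particular,
\[
\dim_\Q\cH(Z,w)=\dim I(Z,w).
\]
\end{theorem}

We prove this in the next three subsections.

\subsection{Passing to a Heegaard Splitting}\label{ss:heeg}

Choose disjoint vertical arcs $c_i\subset Z_i$ from $\Sigma'$ to $\Sigma$, with tubular neighborhoods $N(c_i)$. Then $U=Z_0\setminus N(c_0)$ is a handlebody of genus $g=m+m'$, with boundary $\Sigma\#\Sigma'$. The manifold $Z$ has the Heegaard splitting
\[
U_0=U\cup N(c_1),\qquad U_1=(Z_1\setminus N(c_1))\cup N(c_0).
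\]
Write $U_0$ as the boundary sum of $U$ and a solid torus, and let $B$ be the holonomy around the meridian of $c_1$. This meridian bounds a punctured copy of $\Sigma'$ in $U_1$. Since $w(\Sigma')\ne0$, the Lagrangians of $(Z,w)$ are $L\times\ell_0$ and $L^*$. Here $L$ is a handlebody Lagrangian for $U$, and $L^*$ is the untwisted one for $U_1$.

In $\pi_1(U)$ and $\pi_1(U_1)$, respectively, the meridians of $c_0$ and $c_1$ are conjugate to products of $m'$ commutators of free generators. As $-1$ is a regular value of $\Phi_{m'}$, we obtain the following.
\begin{enumerate}
\item[(i)] $L$ meets $\Lambda$ cleanly in $Q_0\cong P_{m'}\times\SU(2)^{m-m'}$, which is a principal $G$-bundle over $K_0$.
\item[(ii)] $L^*$ meets $\Gamma(\ell_0)$ transversely in $\widetilde K\cong P_{m'}\times\SU(2)^{m-m'}\times\SU(2)$.
\end{enumerate}
The last factor in (ii) is the holonomy $t$ along $c_0$. On $\partial U$ it enters only by conjugating the representation of $\Sigma'$. So $\widetilde K$ is a double cover of the Lagrangian
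\[
K=\pi^{-1}(K_1)\subset\Lambda,
\]
with deck transformation $t\mapsto-t$.

A Hamiltonian isotopy of $M$ lifts to a $G$-invariant one of $X_g$ which preserves $\Lambda$ and is supported near it. Moving $K_0$ and $L$ in this way, we make $K_0$ transverse to $K_1$. Then $L\cap K$ is clean. It consists of one free orbit $O_x$ for each $x\in K_0\cap K_1$.

We will apply Lemma \ref{lem:transfer} to $\Lambda$, with the pairs $(K_0,K_1)$ and $(L,K)$. Choose the spin structure on $\Lambda$ so that the orientation local system on $Q_0$ is trivial. This is possible because $H^1(\Lambda;\Z/2)\to H^1(Q_0;\Z/2)$ is onto. Then choose the spin structure on $K$ so that the local system at the other free end, which is $K$ itself, is trivial. Since the constant quilts are regular, the local systems on the $O_x$ are trivial too.

\begin{lemma}\label{lem:double}
$\cH(Z,w)$ is the direct sum of $HF(L,K)$ and of the same module with $q$ replaced by $-q$.
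\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:transfer} to $\Gamma(\ell_0)$, with the pairs $(L,K)$ and $(L\times\ell_0,L^*)$. We first check the orientation local system on $\widetilde K$, assuming that $L\cap K\neq\emptyset$. The group $\pi_1(\widetilde K)$ is generated by a loop in a $G$-orbit. So it suffices to show that the local system of $CF(L\times\ell_0,L^*)$ is trivial on each orbit. Its monodromy is the product of two signs, which record whether the $G$-action lifts to the spin structures of the two Lagrangians. These signs agree, because the Lagrangians are equivariantly diffeomorphic.

Now give $K$ the local system $\Q\oplus\Q_-$ pushed forward from $\widetilde K$. The leading part of the transfer map is an isomorphism, so
\[
\cH(Z,w)\cong HF(L,K)\oplus HF(L,K;\Q_-).
\]

By Lemma \ref{lem:twist}, it remains to show that the monodromy of $\Q_-$ around the boundary of a disc on $K$ is $(-1)^{k+\ind/4}$. This holds for spheres by Lemma \ref{lem:classes}. The group $\pi_1(K)$ is generated by the diagonal loop in $G\times G$ and by the loop in the second factor. The first has trivial monodromy and bounds a disc with $\omega=k=0$. The second has monodromy $-1$.

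To find a disc for the second loop, join the trivial representation to a point of $K$ by a path $(x_s,y_s)$ in $\Phi_g^{-1}(1)$. Choose it so that $\Phi_{m'}(y_s)$ runs from $1$ to $-1$ in a fixed maximal torus, and conjugate $y_s$ by this torus. This is Goldman's flow \cite{Gol}, with Hamiltonian $\rho(y_s)$. The disc therefore has $k=0$ and area $\pm2$. Its index is $\pm4$, as required.
\end{proof}

\subsection{The Gysin Formula}

Represent $e$ by a rational multiple $\cB$ of a codimension four submanifold pulled back from $M_{m'}$ and disjoint from $K_0\cap K_1$. By the definition of $e$, there is a smooth rational chain $\cS$ of codimension three in $\Lambda$ such that $\partial\cS=\pi^{-1}(\cB)$ and $\cS$ meets a generic $G$-orbit algebraically once. If $m'=1$, then $\cB$ is empty and $\cS=P_m\times\mathrm{pt}$.

In the transfer quilt for $\Lambda$, make the midpoint $z_0$ of the seam a further free end. After folding, this end is a strip in $V=M\times X_g^-$ with both boundaries on $\Lambda$. Let $D=M\times R_g$. On this strip we use a generic family $J_t$ of almost complex structures on $V$, split along $D$ and for $t$ near $\frac12$. We take it close to a split family. By Gromov compactness, all non-constant spheres then have area at least $\frac43$, and Proposition \ref{prop:compact} still applies.

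For generic $p\in\Lambda$, consider the $J_t$-holomorphic strips $\varphi$ in $(V,\Lambda,\Lambda)$ of Maslov index four with $\varphi(-\infty)=p$, modulo translation. Impose one of the conditions
\begin{equation}\label{eq:cond}
\varphi(+\infty)\in\cS,\qquad\text{or}\qquad\varphi(s,\tfrac12)\in\cB\times X_g\ \text{ for a marked }s\in\R.
\end{equation}
Orient the two problems so that the boundary $\partial\cS$ of the first cancels the boundary $s=+\infty$ of the second. Let $f(q)=\sum f_kq^k$ be the total count. These strips have area $2-\frac23k>0$, so $\deg f\le2$.

One new degeneration must be considered: a bubble which carries the marked point to $\cB$. The structure is split there, so the bubble contains a sphere in $M$. This costs at least four dimensions. In our one-dimensional moduli spaces, it must therefore be a single sphere of Chern number two. For a fixed generic structure, the spheres of this kind which meet $\cB$ sweep out a set of codimension two in $M$. A generic path avoids this set, also when the structure varies along the path. So this degeneration does not occur.

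It follows that $f$ is independent of $p$. Indeed, a strip of index four cannot break into two non-constant strips. A constant strip with a bubble cannot satisfy \eqref{eq:cond} along a generic path of points $p$.

\begin{prop}\label{prop:cone}
$CF(L,K)$ is quasi-isomorphic to the cone of
\[
\Psi=(e*)\pm f(q):CF(K_0,K_1)\longrightarrow CF(K_0,K_1),
\]
where the complexes are taken over $\Q[q]$.
\end{prop}

\begin{proof}
Let $\Theta$ be the transfer map. Define $\Xi$ by counting the same quilts with one of two conditions. Either the limit at $z_0$ lies in $\cS$, or a marked point on the ray $(-\infty,0)\times\{\frac12\}$ is mapped to $\cB$. By Proposition \ref{prop:compact} and the discussion above, the one-dimensional moduli spaces have the following ends.
\begin{enumerate}
\item Ordinary breaking at the input or the output gives $\partial\Xi+\Xi\partial$.
\item The marked point escapes through the input. This gives $\Theta\circ(e*)$.
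\item The marked point reaches $z_0$, or the limit at $z_0$ reaches $\partial\cS$. These ends cancel.
\item A strip breaks off at $z_0$ and takes the condition with it. Its index must be four. What remains is a rigid quilt counted by $\Theta$, with a generic limit $p$ at $z_0$. This gives $f(q)\Theta$.
\end{enumerate}
With suitable signs, $\partial\Xi+\Xi\partial=\Theta\Psi$. So $(\Xi,\Theta)$ is a chain map from the cone to $CF(L,K)$.

All terms of $\Psi$ have positive weighted area. The leading part of $\Theta$ sends $x$ to $\pm[O_x]$. That of $\Xi$ sends $x$ to $\pm[O_x\cap\cS]=\pm[\mathrm{pt}]$. These two classes form a basis of $H_*(O_x;\Q)$, so the proof of Lemma \ref{lem:lead} applies.
\end{proof}

\subsection{The Polynomial $f$}

\begin{prop}\label{prop:f}
We have $f_1=\pm2$ and $f_2=0$.
\end{prop}

\begin{proof}
The argument is a family version, over $\xi\in S^2$, of the computation of Seidel elements of circle actions and of their action on invariant Lagrangians \cite{Sei1,MT,CC}. Fix $k\in\{1,2\}$. The group $G$ acts on $V$ and preserves $\Lambda$, $D$ and $\cB\times X_g$. Moreover $\mu_\xi$ vanishes on $\Lambda$.

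\emph{Step 1 (A family of equations).} For $t\in(0,1)$, choose a compactly supported $1$-form $a_t$ on the closed strip such that $da_t$ is a bump form of integral one near $(0,t)$. As $t$ tends to $0$ or $1$, let the support of $a_t$ shrink by rescaling to the corresponding boundary point. The integral $\theta(t)$ of $a_t$ along the upper boundary, suitably oriented, then goes from $0$ to $1$.

For $\kappa\in[0,1]$, consider the Cauchy--Riemann equation on the strip with Hamiltonian term $\pm\kappa\mu_\xi a_t$. Choose the sign so that the energy identity reads
\begin{equation}\label{eq:energy}
E(\varphi)=\omega(\varphi)+\kappa\int\mu_\xi(\varphi)\,da_t\le\omega(\varphi)+\tfrac43.
\end{equation}
The Hamiltonian vector field is tangent to $D$, so intersections with $D$ remain positive.

For $\kappa=1$, a gauge transformation with values in $r_\xi$ removes the Hamiltonian term outside the bump. Normalize it to be the identity at $-\infty$. Its value at $+\infty$ is $r_\xi(\pm\theta(t))$. Let $\cS_{t,\xi}$ be the translate of $\cS$ which this value carries to $\cS$. It has the same boundary as $\cS$.

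We count triples $(t,\xi,\varphi)$, where $\varphi$ is a solution with boundary on $\Lambda$, Maslov index $0$, intersection number $k-1$ with $D$, and $\varphi(-\infty)=p$. We impose \eqref{eq:cond} with $\cS_{t,\xi}$ in place of $\cS$. This problem has dimension zero.

\emph{Step 2 (Invariance).} We first increase $\kappa$ from $0$ to $1$. We then stretch a circle around the bump. The count does not change, for the following reasons.

By \eqref{eq:energy}, a part of a limit which contains the bump and has non-negative intersection with $D$ has $\varepsilon\ge-\frac43$. So its Maslov index is greater than $-4$. This is unaffected by the small perturbations needed for transversality. As the total index is zero, no other part with positive area and non-negative intersection number can split off. Bubbles with negative intersection number are excluded as in Proposition \ref{prop:compact}.

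Suppose that $t$ tends to $0$ or $1$. Then the bump bubbles off at the boundary. The rest of the limit starts at $p$ and satisfies \eqref{eq:cond}, so it is not constant. We have just excluded this.

\emph{Step 3 (The count at $\kappa=0$).} The solutions have area $-\frac23(k-1)$. There are none for $k=2$. For $k=1$ they are constant, and we count the pairs $(t,\xi)$ with $p\in\cS_{t,\xi}$. The map $(\theta,\xi)\mapsto r_\xi(\theta)$ from the suspension of $S^2$ to $G$ is the double cover. Since $\cS$ meets an orbit once, the count is $\pm2$.

\emph{Step 4 (The count after stretching).} A limit consists of a stable holomorphic section of the Seidel fibration of $r_\xi$ over $S^2$, attached at $(0,t)$ to a stable strip $\varphi'$. The latter satisfies \eqref{eq:cond}, so $\omega(\varphi')>0$.

Write the class of the section as $\sigma+\beta$, where $\sigma$ is the class of the constant sections in $M\times F_\xi$. By \eqref{eq:energy}, $\omega(\beta)\ge0$, with equality only for these constant sections. Along them the vertical tangent bundle is the sum of a trivial bundle and $\mathcal O(-1)^2$. So they are regular and have intersection number $-1$ with $D$. It follows that $[\varphi']+\beta$ has Maslov index four and intersection number $k$. Hence
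\[
\omega(\varphi')+\omega(\beta)=2-\tfrac23k\le\tfrac43.
\]
For split structures, $\omega(\beta)$ is the sum of a non-negative multiple of $\frac43$ and a non-negative multiple of $2$. So it is zero or at least $\frac43$, and the same holds for nearby structures by Gromov compactness. Therefore $\omega(\beta)=0$, and the section is constant.

As $\xi$ varies, the constant sections evaluate diffeomorphically onto the connected manifold $D$. The limits are thus the strips counted by $f_k$, each with a choice of one of its $k$ transverse intersections with $D$. This choice fixes $t$, $\xi$ and the translation parameter. By gluing at an interior node \cite[Chapter 10]{McS}, the count is $\pm kf_k$. Comparison with Step 3 proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gysin}]
By Proposition \ref{prop:f}, we have $\Psi=(e*)\pm2q\pm f_0$. This map is injective. Its cokernel is the Floer complex of $(K_0,K_1)$ over $\Q$, on which $q$ acts by $\pm\bigl(\frac12(e*)+c\bigr)$. The theorem follows from Proposition \ref{prop:cone}, Lemma \ref{lem:double} and \eqref{eq:DFL}.
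\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

\subsection{Results from Gauge Theory}

Recall from \cite{Fr1} that $\Ired(Y)$ is the common kernel of the maps $\delta v^i$ on $I(Y)$, divided by the span of the classes $v^i\delta'$. We use the following results.
\begin{enumerate}
\item[(G1)] The operator $u^2-64$ is nilpotent on $\Ired(Y)$, and on $I(Z,w)$ for admissible $(Z,w)$ \cite[Theorems 9 and 10]{Fr1}. These modules are unchanged by $u\mapsto-u$, because $u$ has degree $4$ modulo $8$. For $w\neq0$, the group $I(T^3,w)$ has dimension two.
\item[(G2)] If $Z$ is admissible and $Y$ is of type (a) or (b), then $I(Y\#Z)$ is the homology of $\widehat C(Y)\otimes_{\Q[u]}C(Z)$, where $u$ acts on $C(Z)$ by $\pm v$. This is Fukaya's connected sum theorem \cite{Fuk}, in the two forms proved in \cite[Section 9]{Sca}. Hence
\[
\dim I(Y\#Z)=\dim\Tor_*^{\Q[u]}(\widehat I(Y),I(Z)).
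\]
\item[(G3)] We have $h(Y)=\lambda(Y)-\frac12\chi(\Ired(Y))$. Moreover $I(Y)\cong\Ired(Y)\oplus\Q^{2|h(Y)|}$, with the last summand even for $h>0$ and odd for $h<0$. The Poincar\'e sphere has $\Ired=0$ and $|h|=1$ \cite{Fr1}.
\item[(G4)] Surgery with coefficient $-1$ on a knot of genus at most one increases $h$ by $0$ or $1$. The invariant $h$ is unbounded on $-1$ surgeries on the $(2,2n+1)$ torus knots \cite{Fr1,Fr2}.
\end{enumerate}

\begin{lemma}\label{lem:structure}
For a homology sphere, $\widehat I(Y)\cong\Q[u]\oplus\Ired(Y)$.
\end{lemma}

\begin{proof}
The subcomplex of $\widehat C(Y)$ generated by the first summand is acyclic. The quotient is $C\oplus\Q[u]$, with differential $(y,r)\mapsto(-dy-2r(v)\delta',0)$. Here $u(y,r)=(vy,ur+\delta y)$, and we have used that $\delta v^i\delta'=0$ for degree reasons. The formula
\[
(y,r)\longmapsto r+\delta(u-v)^{-1}y
\]
defines a $\Q[u]$-linear chain map to $\Q(u)$. Expanding in $u^{-1}$ shows that its kernel on homology is $\Ired(Y)$. Its image is non-zero, because some non-zero polynomial $r$ has $r(v)\delta'=0$. The image is finitely generated, so it is free of rank one.
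\end{proof}

\subsection{The Support of $\cH$}

A \emph{genus one surgery} is a $\pm1$ surgery on a knot which bounds a surface of genus one. By Proposition \ref{prop:triangle}, its two sides lie in an exact triangle whose third term contains a torus on which $w$ is non-zero. Changing a self-crossing of a component in a surgery diagram is such a surgery, since the crossing disc can be tubed along that component. The reduction below follows Fr\o yshov's proof of (G1).

Write $S_m$ for $S^1\times\Sigma_m$, with the non-zero class $w$ pulled back from $\Sigma_m$. Zero surgeries always carry their non-zero class $w$.

\begin{prop}\label{prop:support}
\leavevmode
\begin{enumerate}
\item If $w$ is non-zero on a torus in $Z$, then $q^2-4$ annihilates $\cH(Z,w)$.
\item If $Z$ is $S_m$, or zero surgery on a knot in $S^3$, then $q^2-4$ is nilpotent on $\cH(Z)$.
\item If $Y$ is a homology sphere, then $\cH(Y)$ has rank one, and $q^2-4$ is nilpotent on $T(Y)$.
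\end{enumerate}
\end{prop}

\begin{proof}
In (1) take $m'=1$, so that $e=0$. By Theorem \ref{thm:gysin}, $q$ acts on the two summands by opposite scalars. Let $\pm q_0$ be these scalars for $T^3$. If $q_0=0$, then $\cH(T^3\#T^3)$ has dimension $8$ by \eqref{eq:kunneth}. But $I(T^3\#T^3)$ has dimension $4$ by (G1) and (G2), which contradicts Theorem \ref{thm:gysin}. So $q_0\ne0$.

Let $Z$ be as in (1), with $\cH(Z)\ne0$. Then $I(Z\#T^3)\neq0$ by (G1) and (G2), so $\cH(Z\#T^3)\ne0$. By \eqref{eq:kunneth}, the scalars of $Z$ are $\pm q_0$. Thus (1) holds with $q_0^2$ in place of $4$. In particular, a genus one surgery does not change $\cH$ after $q^2-q_0^2$ is inverted.

Crossing changes connect zero surgery on a knot to $S^1\times S^2$. The class $w$ stays non-zero, since a Seifert surface can be chosen disjoint from the crossing circle. For $S^1\times S^2$ with $w\neq0$ the two Lagrangians are disjoint. Next, $S_m$ is zero surgery on a link consisting of a knot and $2m$ circles disjoint from a Seifert surface of that knot. Use the triangle to replace the framings of these circles, one at a time, by $\infty$ and $1$. This reduces $S_m$ to zero surgeries on knots. We obtain (2) with $q_0^2$ in place of $4$.

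Every homology sphere is $\pm1$ surgery on a boundary link \cite{Mat}, and self-crossing changes turn a boundary link into an unlink \cite{CF}. So every homology sphere is connected to $S^3$ by genus one surgeries. This gives (3) with $q_0^2$ in place of $4$.

It remains to find $q_0$. For $S_2$, both $K_i$ are the diagonal, and $HF(K_0,K_1)=QH^*(M_2)$. Quantum multiplication by $p_1(P_2)$ on this ring has two eigenvalues, which differ by $16$ \cite{Mun}. Since $\frac12e=\pm\frac14p_1$, Theorem \ref{thm:gysin} gives two eigenvalues of $q$ which differ by $4$. Hence $q_0=\pm2$.
\end{proof}

The \emph{order} of $(Y,w)$ is the size of the largest Jordan block with eigenvalue $2$ in the torsion of $\cH(Y,w)$. It is zero if there is no such block.

\begin{lemma}\label{lem:order}
A genus one surgery changes the order by at most one. The orders of the $S_m$ are unbounded.
\end{lemma}

\begin{proof}
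Localize at $q=2$. The map in the triangle has kernel and cokernel killed by $q-2$. The same then holds for its restriction to the torsion submodules, which proves the first claim.

In $H^*(M_m;\Q)$ we have $e^{m-1}\ne0$ \cite{Tha}. Quantum powers agree with classical ones up to terms of lower degree. So the minimal polynomial of $e*$ on $QH^*(M_m)$ has degree at least $m$. By Proposition \ref{prop:support} it has at most two distinct roots. By Theorem \ref{thm:gysin}, the order of $S_m$ is at least $m/2$.
\end{proof}

\subsection{Comparison of Jordan Forms}

Let $Y$ be a pair of type (a) or (b). For $j\ge1$, let $s_j(Y)$ be the rank of $\cH(Y)$ plus twice the number of its Jordan blocks of size at least $j$ at $q=2$. Define $t_j(Y)$ in the same way from $\widehat I(Y)$ at $u=8$. Both sequences are non-increasing.

Call an admissible pair $Z$ a \emph{test pair} if $q^2-4$ is nilpotent on $\cH(Z)$. For two blocks of sizes $i$ and $j$ with the same eigenvalue, $\Tor_*$ consists of two blocks of size $\min(i,j)$. So \eqref{eq:kunneth} shows that $Y\#Z$ is again a test pair, and that
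\begin{equation}\label{eq:mult}
s_j(Y\#Z)=s_j(Y)s_j(Z).
\end{equation}
Both theories are symmetric under a change of sign of the variable. By (G2), the equality $\dim\cH(Y\#Z)=\dim I(Y\#Z)$ therefore reads
\begin{equation}\label{eq:pair}
\sum_js_j(Y)s_j(Z)=\sum_jt_j(Y)t_j(Z).
\end{equation}

\begin{lemma}\label{lem:step}
Suppose that $s_j=t_j$ on all pairs of type {\rm(a)} or {\rm(b)} for every $j<n$. If some test pair $Z$ has $s_n(Z)>s_{n+1}(Z)$, then $s_n=t_n$ on all such pairs.
\end{lemma}

\begin{proof}
We may omit the terms with $j<n$ from \eqref{eq:pair}. Let $Z^N$ be the connected sum of $N$ copies of $Z$. For $j\ge n$ put
\[
x_j=s_j(Z^N)/s_n(Z^N),\qquad y_j=t_j(Z^N)/s_n(Z^N).
\]
By \eqref{eq:mult}, $x\to(1,0,0,\dots)$ in $\ell^1$ as $N\to\infty$. Apply \eqref{eq:pair} to the test pair $Z^N$, first with $Y=S^3$ and then with $Y=Z^N$. This gives $\sum y_j\to1$ and $\sum y_j^2\to1$. Since $y$ is non-negative and non-increasing,
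\[
\frac{\sum y_j^2}{\sum y_j}\le y_n\le\sum y_j.
\]
So $y\to(1,0,0,\dots)$ in $\ell^1$ as well. Now apply \eqref{eq:pair} to an arbitrary $Y$ and to $Z^N$, divide by $s_n(Z^N)$, and pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case {\rm(a)}]
Let $n$ be the order of $Y$. Connect $Y$ to $S^3$ by genus one surgeries. By Lemma \ref{lem:order}, for each $1\le j\le n$ some homology sphere $Y_j$ in this sequence has order $j$. Choose $Z=S_m$ of order greater than $n$. Then $s_j(Y_j\#Z)>s_{j+1}(Y_j\#Z)$ by \eqref{eq:mult}. By Lemma \ref{lem:step} and induction, $s_j=t_j$ on all pairs for $j\le n$.

For $j>n$ we have $s_j(Y)=1$. Applying \eqref{eq:pair} to $Y$ and to $S^3$ gives
\[
\sum_{j>n}t_j(Y)t_j(Z)=\sum_{j>n}s_j(Z)=\sum_{j>n}t_j(Z)>0.
\]
Here $t_j(Y)\ge1$ and $t_{n+1}(Z)>0$, so $t_{n+1}(Y)=1$. Thus $s_j(Y)=t_j(Y)$ for all $j$.

Both modules have rank one. With $u=4q$, their torsion is supported at $q=\pm2$ and is symmetric, by Proposition \ref{prop:support}, Lemmas \ref{lem:twist} and \ref{lem:structure}, and (G1). Hence they are isomorphic.
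\end{proof}

\subsection{The $h$-Invariant}

By Proposition \ref{prop:triangle}, there is a universal sign $\varsigma$ with the following property. If $Y'$ and $Z$ are the $\varsigma$ surgery and the zero surgery on a knot $\gamma$ in a homology sphere $Y$, then the triangle contains a map
\[
F:\cH(Y)\longrightarrow\cH(Y')
\]
and has third term $\cH(Z)$. Since $\cH(Z)$ is torsion, $F$ is non-zero on the free quotients. Let $n(\gamma)\ge0$ be its order of vanishing there at $q=2$. Put $\tau(Y)=\frac12\chi(T(Y))$.

\begin{lemma}\label{lem:euler}
If $\gamma$ has genus at most one, or if $Y=S^3$, then
\[
\tau(Y')-\tau(Y)+n(\gamma)=-\varsigma\bigl(\lambda(Y')-\lambda(Y)\bigr).
\]
\end{lemma}

\begin{proof}
The left side is the Euler characteristic of the cone of $F$, localized at $q=2$. By Proposition \ref{prop:support} and Lemma \ref{lem:twist}, it equals $\pm\frac12\chi(\cH(Z))$. In this proof, each $\pm$ denotes a sign which depends only on the Heegaard genus.

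Make the construction of Subsection \ref{ss:heeg} with $\Sigma'$ a capped Seifert surface. Choose the splitting so that the dual knot meets each $Z_i$ in a vertical arc. Let $c_1$ be its arc in $Z_1$, and let $c_0$ be parallel to its arc in $Z_0$. Then the dual knot is the core of the solid torus summand of $U_0$. So the same Lagrangians $L$ and $L^*$ describe the whole triangle.

For $\ell=\ell_\infty,\ell_0,\ell_1$, let $\iota(\ell)$ be the intersection number of $(L\times\ell)/G$ and $L^*/G$ in the irreducible part of the character variety. In the proof of Theorem \ref{thm:gysin}, a generator $x$ of the cokernel of $\Psi$ has the parity of $[O_x]$. By Lemma \ref{lem:double}, $\chi(\cH(Z))$ is therefore the count of the orbits in $(L\times\ell_0)\cap L^*$, signed by the parities of their fundamental classes. Up to a common sign, these are the intersection signs in the quotient. Hence $\chi(\cH(Z))=\pm\iota(\ell_0)$.

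Next we use Casson's difference cycle \cite{AM}. The deformation of arcs in the pillowcase carries $\ell_1$ to $\ell_\infty\cup\ell_0$. A reducible representation of the knot group has $B=1$. So the only reducible intersection during the deformation is the trivial representation, and it stays transverse. Thus $\iota(\ell_1)=\iota(\ell_\infty)+\iota(\ell_0)$ for compatible orientations. Our grading convention orients the Lagrangians of $Y$ and $Y'$ to have intersection number one. By Casson's definition, the corresponding values of $\iota$ are $2\lambda(Y)$ and $2\lambda(Y')$, up to a common sign $\pm$.

This proves the formula with a sign $\kappa_g$ in place of $-\varsigma$, where $g$ may be any large even number. To find $\kappa_g$, take $Y=S^3$ and let $\gamma$ be the trefoil for which $Y'$ is a Poincar\'e sphere. Then $\tau(Y)=\tau(Y')=0$ by case (a) of Theorem \ref{thm:main}. So $\kappa_g\lambda(Y')=n(\gamma)\ge0$. By (G3) and (G4), $-\varsigma\lambda(Y')=-\varsigma h(Y')=1$. Hence $\kappa_g=-\varsigma$.
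\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Put $\nu=-\varsigma$, and consider a genus one surgery from $Y$ to $Y'$. By Lemma \ref{lem:euler}, the quantity $\nu\lambda-\tau$ increases by $n(\gamma)$. This is $0$ or $1$ by Proposition \ref{prop:support}(1). By (G4), $\nu h$ also increases by $0$ or $1$. Case (a) of Theorem \ref{thm:main} and the symmetry of the modules give
\[
\tau\equiv\tfrac12\dim T=\tfrac12\dim\Ired\equiv\tfrac12\chi(\Ired)\pmod2.
\]
So the two increments have the same parity, and they are equal. Both quantities vanish on $S^3$. Hence $\nu h=\nu\lambda-\tau$ for every homology sphere, which is (2). Statements (1) and (3) follow from (G3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case {\rm(b)}]
For a knot $\gamma\subset S^3$, Lemma \ref{lem:euler} and Theorem \ref{thm:h} give $n(\gamma)=|h(Y')|$. The cokernel of $F$ embeds in $\cH(Z)$ and surjects onto $\Q[q]/(q-2)^{n(\gamma)}$. By (G4), after taking mirror images if necessary, the orders of zero surgeries on knots are unbounded. By Lemma \ref{lem:order} and crossing changes, every positive integer is the order of a zero surgery.

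These are test pairs, so Lemma \ref{lem:step} gives $s_j=t_j$ for all $j$ and all pairs. For an admissible pair, the part of $\cH$ supported at $q=\pm2$ is therefore isomorphic to $I$. By the equality of dimensions in Theorem \ref{thm:gysin}, this part is all of $\cH$.
\end{proof}

\section{Possible Generalizations}\label{sec:gen}

\subsection{Gradings and Naturality}

By Lemma \ref{lem:classes}, $\cH(Y,w)$ is relatively $\Z/8$-graded, with $q$ of degree four. Connected sums with admissible pairs do not detect the degrees of individual Jordan blocks. The following refinement will therefore need a further idea.

\begin{conjecture}
With compatible orientation conventions, the isomorphism of Theorem \ref{thm:main} can be induced by a $\Z/8$-graded chain homotopy equivalence which is natural for cobordisms.
\end{conjecture}

\subsection{The Borel Construction}

Proposition \ref{prop:f} suggests that the derivative of the Floer differential with respect to $q$ is homotopic to twice the action of the fundamental class of $G$. Such a relation would connect $\cH$ with the equivariant theories of \cite{DF1,Caz2}.

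\begin{conjecture}
The $G$-equivariant Floer homology of $(L_0,L_1)$ in $X_g\setminus R_g$, taken with polynomial coefficients in $H^*(BG;\Q)=\Q[p_1]$, is isomorphic to $\cH(Y,w)$ with $p_1=4q$.
\end{conjecture}

\end{document}
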